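\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{mainthm}{Theorem}
\newtheorem{cor}[mainthm]{Corollary}
\newtheorem{Hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{defi}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Pb}{\mathbb{P}^1}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Ps}{\mathscr{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ob}{\overline{O}}

\title{The Sixth Moment of Trilinear Periods}
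\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be any lattice in $\PSL_2(\R)$ and let $f_1,f_2$ be two fixed cusp forms for $\Gamma$, either Maass forms or holomorphic forms of the same weight. Let $d_j$ be the normalized absolute square of the period of $f_1\overline{f}_2$ against the Laplace eigenfunction of spectral parameter $t_j$. We prove that $\sum_{t_j\leqslant T}d_j^3\ll T^{4+\eps}$, whereas the Weyl bound yields only the exponent $14/3$. The proof iterates a functional equation for a period of four automorphic distributions, and it uses no arithmetic. For the modular group we deduce the bound $T^{4+\eps}$ for the third moment of $L(f_1\otimes f_2\otimes u_j,\tfrac12)$ and for the sixth moment of $L(f_1\otimes f_2,\tfrac12+it)$. This is the cuspidal counterpart of the twelfth moment theorems of Heath-Brown and Jutila.
\end{abstract}

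\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a lattice in $\PSL_2(\R)$ and let $(u_j)$ be an orthonormal basis of the discrete spectrum of $\Gamma\backslash\Hb$, with eigenvalues $\frac14+t_j^2$. The period of $u_j$ against a product of two fixed cusp forms decays exponentially in $t_j$ \cite{Good,Sarnak,BR1}. After the Archimedean factor is removed from its absolute square, there remains a number $d_j\geqslant0$, which in arithmetic cases is essentially a central value of a triple product $L$-function. Bernstein and Reznikov proved for compact quotients that $\sum_{t_j\leqslant T}d_j\ll T^2$, and conjectured that $d_j\ll t_j^\eps$ \cite{BR2,BR3}.

For the modular group with both fixed forms Eisenstein, the role of $d_j$ is played by $L(u_j,\frac12)^4$. Here Jutila \cite{Jutila} proved
\begin{equation}\label{Jut}
\sum_{t_j\leqslant T}L(u_j,\tfrac12)^{12}\ll T^{4+\eps},
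\end{equation}
in analogy with Heath-Brown's theorem on the zeta function \cite{HB}. This estimate contains the Weyl bound, and it also says that very few forms come close to that bound. We prove the analogue of \eqref{Jut} for two cusp forms, on every hyperbolic surface of finite area.

\subsection{The idea of the proof}
A cusp form has a boundary value $O(x)$, which is a distribution on the projective line with values in the functions on $X=\Gamma\backslash\PSL_2(\R)$. Up to an explicit factor, the period
\begin{equation}\label{Four}
\int_XO_1(x_1)O_2(x_2)\Ob_1(x_3)\Ob_2(x_4)
\end{equation}
depends only on the cross ratio of the four points. View them as the vertices of an ideal quadrilateral. The distances $r$ and $r^*$ between its two pairs of opposite sides satisfy
\begin{equation}\label{Dual}
\sinh(r/2)\sinh(r^*/2)=1.
\end{equation}
If we expand \eqref{Four} as an inner product of $O_1O_2$ with itself, we see the Fourier transform of $\sum_jd_j\delta_{t_j}$ at $r$. If we expand it as an inner product of $\Ob_1O_1$ with $O_2\Ob_2$, we see a similar Fourier transform at $r^*$. By \eqref{Dual}, the fluctuations of the $d_j$ over intervals of length $\Delta$ at height $T$ are thus governed by the spectrum at height $T/\Delta$. We use this in two steps.
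\begin{enumerate}
\item Plancherel's theorem in $r$ bounds the mean square of these fluctuations by the mean square of the masses of \emph{unit} intervals at height $T/\Delta$.
\item By positivity, a unit interval of mass well above $T\Delta$ forces a large fluctuation at scale $\Delta$. So the mean square over unit intervals at height $T$ is controlled by the same quantity at a lower height, and the inequality can be iterated.
\end{enumerate}

Expanding a fourfold period in two ways is a device of Bernstein and Reznikov \cite{BR3,Reznikov} and of Michel and Venkatesh \cite{MV}. Its formulation by functions of the cross ratio is used for holomorphic forms in \cite{KMP,Boot}. For Eisenstein series it corresponds to the formula of Kuznetsov and Motohashi \cite{Moto}. Counting large values through a moment over short intervals and its dual is the strategy of \cite{HB,Jutila}, and of Humphries and Khan \cite{HK} in the weight aspect.

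\subsection{Statement of results}
We fix a lattice $\Gamma$, not necessarily arithmetic or cocompact, and two forms $f_1,f_2$ for $\Gamma$ subject to the following condition.

\begin{Hyp}\label{Hyp1}
One of the following holds.
\begin{enumerate}
\item[(M)] $f_1,f_2$ are Maass cusp forms (non-constant eigenfunctions if $\Gamma$ is cocompact). Exceptional eigenvalues are allowed. We put $k=0$.
\item[(H)] $f_1,f_2$ are holomorphic cusp forms of the same even weight $k\geqslant2$.
\end{enumerate}
\end{Hyp}

\subsubsection{Short intervals and the sixth moment}
Set $F=y^kf_1\overline f_2$ and, for $t_j\geqslant1$,
$$d_j:=t_j^{2-2k}e^{\pi t_j}|\langle F,u_j\rangle|^2 .$$
For an interval $I\subset[1,\infty)$ we add the Eisenstein series $E_{\mathfrak a}$ of the cusps, if there are any, and define
$$\M(I):=\sum_{t_j\in I}d_j+\sum_{\mathfrak a}\int_It^{2-2k}e^{\pi t}\left|\left\langle F,E_{\mathfrak a}(\cdot,\tfrac12+it)\right\rangle\right|^2\frac{dt}{2\pi}.$$
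The first theorem says that the Lindel\"of bound holds on average in almost all short intervals. We write $x_+=\max(x,0)$.

\begin{mainthm}\label{Thm1}
Assume Hypothesis \ref{Hyp1} and let $\eps>0$. There is a constant $C=C(\Gamma,f_1,f_2,\eps)$ such that, for all $1\leqslant H\leqslant T$,
$$\int_T^{2T}\Big(\M([\tau,\tau+H])-CHT^{1+\eps}\Big)_+^2\,d\tau\ll_{\Gamma,f_1,f_2,\eps}T^{3+\eps}.$$
\end{mainthm}

\begin{mainthm}\label{Thm2}
Assume Hypothesis \ref{Hyp1}. For $p\in\{2,3\}$ and $\eps>0$,
$$\sum_{1\leqslant n\leqslant T}\M([n,n+1))^p\ll_{\Gamma,f_1,f_2,\eps}T^{p+1+\eps}.$$
In particular,
$$\sum_{1\leqslant t_j\leqslant T}d_j^2\ll T^{3+\eps}\qquad\text{and}\qquad\sum_{1\leqslant t_j\leqslant T}d_j^3\ll T^{4+\eps}.$$
\end{mainthm}

\begin{remark}
The closest earlier results bound a single short interval.
\begin{enumerate}
\item For Maass forms on compact surfaces, Bernstein and Reznikov \cite{BR3} obtained $d_j\ll t_j^{5/3+\eps}$.
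\item The Weyl bound $d_j\ll t_j^{4/3+\eps}$ is due to Blomer, Jana and Nelson \cite{BJN} for the modular group. For holomorphic forms on arbitrary compact surfaces it is due to Adve, Bonifacio, Kravchuk, Maz\'a\v c, Pal, Radcliffe and Rogelberg \cite{Boot}.
\end{enumerate}
Combined with the first moment, the Weyl bound gives the exponents $10/3$ and $14/3$ in place of $3$ and $4$. It allows $T^{2/3+\kappa}$ forms with $t_j\leqslant T$ and $d_j\geqslant T^{4/3-\kappa}$, while Theorem \ref{Thm2} allows only $O(T^{3\kappa+\eps})$.
\end{remark}

\begin{remark}
By H\"older's inequality, the exponent $p+1$ for unit intervals is best possible whenever $\M([1,T])\gg T^2$. For the moments of the individual $d_j$, the conjecture of Bernstein and Reznikov predicts $T^{2+\eps}$, and we do not reach this. Like \eqref{Jut}, Theorem \ref{Thm2} recovers the pointwise Weyl exponent but does not lower it.
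\end{remark}

\subsubsection{Moments of $L$-functions}
Now let $\Gamma=\PSL_2(\Z)$, and let $u_j$ run over the Hecke--Maass cusp forms. All $L$-functions are taken without their Archimedean factors.

\begin{mainthm}\label{Thm3}
Let $f_1,f_2$ be Hecke eigenforms for $\PSL_2(\Z)$ satisfying Hypothesis \ref{Hyp1}. For $p\in\{2,3\}$ and $\eps>0$,
$$\sum_{t_j\leqslant T}L(f_1\otimes f_2\otimes u_j,\tfrac12)^p\ll_{f_1,f_2,\eps}T^{p+1+\eps}.$$
\end{mainthm}

For $f_1=f_2=f$ this bounds the moments of $L(\mathrm{Sym}^2f\otimes u_j,\frac12)L(u_j,\frac12)$. The continuous spectrum gives the following.

\begin{cor}\label{Cor4}
Let $f_1,f_2$ be as in Theorem \ref{Thm3}, and of the same parity in case $\mathrm{(M)}$. Then
$$\int_0^T\left|L(f_1\otimes f_2,\tfrac12+it)\right|^6dt\ll_{f_1,f_2,\eps}T^{4+\eps}.$$
\end{cor}

\section{Automorphic Preliminaries}

\subsection{Notation and conventions}
Implied constants may depend on $\eps$, on $\Gamma$ and on the fixed forms or distributions.

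\subsubsection{The group}
Let $G=\PSL_2(\R)$ and $X=\Gamma\backslash G$. The group acts on functions on $X$ by right translation, and on $\Pb=\R\cup\{\infty\}$ by M\"obius maps, with derivative $g'(x)$. Put
$$\mathsf A=\tfrac12\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right),\qquad
\mathsf B=\tfrac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right),\qquad
\mathsf W=\tfrac12\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right),\qquad
\Omega=\mathsf W^2-\mathsf A^2-\mathsf B^2 .$$
Then $a_r=\exp(r\mathsf A)$ acts by $x\mapsto e^rx$, and $S=\exp(\R\mathsf B)$ is the stabilizer of the ordered pair $(1,-1)$.

\subsubsection{Principal series}
For $\sigma\in\mathbb C$, let $\D_\sigma$ be the space of smooth densities $v(x)|dx|^\sigma$ on $\Pb$, with the action $(gv)(gx)g'(x)^\sigma=v(x)$. The Casimir element $\Omega$ acts on it by $\sigma(1-\sigma)$, and $v^\circ_\sigma(x)=(1+x^2)^{-\sigma}$ is its spherical vector. For $\sigma=\frac12+it$ with $t$ real, its completion in $L^2(\R)$ is an irreducible unitary representation $\pi_t$.

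\subsubsection{Spectral decomposition}
We write $L^2(X)=\int^\oplus\pi\,d\pi$ with $\pi$ irreducible, where $d\pi$ is the counting measure on the discrete part. We denote by $\xi_\pi$ the components of a vector $\xi$, and by $\lambda_\pi\in\R$ the eigenvalue of $\Omega$. If $\lambda_\pi=\frac14+t_\pi^2$ with $t_\pi>0$, we identify $\pi$ with $\pi_{t_\pi}$. Thus
\begin{equation}\label{Mspec}
\M(I)=\int_{t_\pi\in I}t_\pi^{2-2k}e^{\pi t_\pi}\|F_\pi\|^2\,d\pi .
\end{equation}

\subsection{Automorphic distributions}\label{SecDist}

\begin{defi}
An \emph{automorphic distribution of weight} $s\in\mathbb C$ is a continuous $G$-equivariant linear map $O:\D_{1-s}\to L^\infty(X)$. We write $O(v)=\int v(x)O(x)\,dx$, so that equivariance reads
\begin{equation}\label{Equiv}
g\,O(x)=g'(x)^sO(gx).
\end{equation}
The conjugate $\Ob(v):=\overline{O(\overline v)}$ has weight $\overline s$.
\end{defi}

Let $f$ be a Maass cusp form of eigenvalue $s(1-s)$, where we choose $0<\re s\leqslant\frac12$. The smooth vectors of the representation generated by $f$ form a copy of $\D_{1-s}$, and their sup norms are bounded by a Sobolev norm (see \cite{BR1}). Hence there is an $O_f$ of weight $s$ with $O_f(v^\circ_{1-s})=f$.

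Let $f$ be a holomorphic cusp form of weight $k=2s$. For $z\in\Hb$, let $O_f(z)$ be the function $\Gamma h\mapsto f(hz)h'(z)^s$ on $X$. It is holomorphic in $z$, it satisfies \eqref{Equiv}, and $\|O_f(z)\|_\infty\ll(\operatorname{Im}z)^{-s}$. Its boundary value is therefore an automorphic distribution of weight $s$.

\subsection{The spectral components of a product}\label{SecProd}
Let $(O_1,O_2)$ be a pair of automorphic distributions of weights $s_1,s_2$. We put
$$\theta=\re(s_1+s_2),\qquad\delta=s_1-s_2 .$$
By the kernel theorem, $B(v_1\otimes v_2)=O_1(v_1)O_2(v_2)$ extends to a continuous equivariant map from the smooth densities on $\Pb\times\Pb$ to $L^2(X)$. The source is nuclear, so for almost all $\pi$ there are continuous equivariant maps $B_\pi$ with $B(w)_\pi=B_\pi(w)$ (the Gelfand--Kostyuchenko theorem, see \cite{Bernstein}). We ignore null sets of $\pi$ from now on.

The group $G$ is transitive on ordered pairs of distinct points. By Frobenius reciprocity, there is a distribution vector $\eta=O_1(1)O_2(-1)$ of $L^2(X)$ such that
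\begin{equation}\label{Eta}
g\eta=g'(1)^{s_1}g'(-1)^{s_2}\,O_1(g(1))\,O_2(g(-1))
\end{equation}
as distributions in $g$. In particular $h\eta=h'(1)^\delta\eta$ for $h\in S$. Like every distribution vector, $\eta$ is a finite sum $\sum_iD_i\xi_i$, with $\xi_i\in L^2(X)$ and $D_i$ in the enveloping algebra. Its component $\eta_\pi=\sum_iD_i\xi_{i,\pi}$ is attached to $B_\pi$ in the same way.

Throughout, $t_0$ is a sufficiently large constant depending on the weights.

\begin{lemma}\label{LemKernel}
Let $t_\pi\geqslant t_0$ and $\sigma=\frac12+it_\pi$. There are numbers $c^+_\pi,c^-_\pi$ such that, on triples of distinct points, the kernel of $B_\pi$ is
\begin{equation}\label{Kernel}
\beta_\pi(x_1,x_2;x)=c_\pi^\pm\left|\frac{x_1-x_2}2\right|^{\sigma-s_1-s_2}|x-x_1|^{-\sigma-\delta}|x-x_2|^{-\sigma+\delta}.
\end{equation}
The sign is $+$ on the orbit of $(1,-1,0)$ and $-$ on the orbit of $(1,-1,\infty)$. Moreover $\eta_\pi=\beta_\pi(1,-1;\cdot)$, where the singularities at $\pm1$ are interpreted by analytic continuation in the exponents.
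\end{lemma}

\begin{proof}
The group acts simply transitively on each of the two orbits, and \eqref{Kernel} has the required equivariance. This gives the first claim. The difference $\eta_\pi-\beta_\pi(1,-1;\cdot)$ is supported in $\{\pm1\}$ and transforms under $S$ by $h'(1)^\delta$. The characters of $S$ that occur in distributions with this support are $h'(1)^{\pm(n+1-\sigma)}$ with $n\geqslant0$. Since $t_\pi>|\delta|$, the difference vanishes.
\end{proof}

We write $|c_\pi|^2=|c^+_\pi|^2+|c_\pi^-|^2$.

\begin{defi}
The \emph{measure of the pair} $(O_1,O_2)$ is the measure $\nu=\nu^++\nu^-$ on $[t_0,\infty)$ given by
$$\nu^\pm(I)=\int_{t_\pi\in I}t_\pi^{2-2\theta}|c_\pi^\pm|^2\,d\pi .$$
We put $\nu[n]=\nu([n,n+1))$. A number $\alpha\geqslant3$ is \emph{admissible} for the pair if $\sum_{n\leqslant T}\nu[n]^2\ll T^\alpha$ for $T\geqslant1$.
\end{defi}

\section{Estimates for Spectral Components}

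\subsection{A mean value}
The following argument is the test vector method of \cite{BR2}.

\begin{lemma}\label{LemMean}
We have $\nu([t_0,T])\ll T^2$. In particular, $4$ is admissible for every pair.
\end{lemma}

\begin{proof}
Fix $v\in C_c^\infty(-1,1)$ non-negative and of integral $1$. Let $\rho=c/T$ with a small constant $c$, and set
$$v_1(x)=\rho^{s_1-1}v\Big(\frac{x-1}\rho\Big),\qquad v_2(x)=\rho^{s_2-1}v\Big(\frac{x+1}\rho\Big).$$
These are $G$-translates of fixed vectors of $\D_{1-s_1}$ and $\D_{1-s_2}$. Hence $\|O_i(v_i)\|_\infty\ll1$ and $\|B(v_1\otimes v_2)\|\ll1$.

Let $t_0\leqslant t_\pi\leqslant T$, and let $|x|\leqslant\frac12$ or $2\leqslant|x|\leqslant3$. On the support of $v_1\otimes v_2$ we have $\beta_\pi(x_1,x_2;x)=\beta_\pi(1,-1;x)(1+O(c))$. Integrating over $x_1,x_2$ and taking the $L^2$-norm over these $x$, we find $\|B_\pi(v_1\otimes v_2)\|\gg T^{-\theta}|c_\pi|$. Therefore
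$$\int_{t_0\leqslant t_\pi\leqslant T}|c_\pi|^2d\pi\ll T^{2\theta},$$
and a dyadic summation completes the proof.
\end{proof}

\subsection{Matrix coefficients}\label{SecCoef}
Let $\eta,\widetilde\eta$ be the vectors of two pairs, with coefficients $c^\pm_\pi,\widetilde c_\pi^{\,\pm}$. The matrix coefficient $g\mapsto\langle g\eta,\widetilde\eta\rangle$ is a distribution on $G$, and it transforms by a character of $S$ on either side. Put
\begin{equation}\label{Br}
\mathsf B_r:=\Ad(a_r)\mathsf B=\cosh r\;\mathsf B+\sinh r\;\mathsf W .
\end{equation}
The map $(\widetilde h,r,h)\mapsto\widetilde ha_rh$ is a diffeomorphism of $S\times(0,\infty)\times S$ onto an open subset of $G$, with Jacobian proportional to $\sinh r$. We may thus define distributions on $r>0$ by
$$\Ps(r):=\sqrt{\sinh r}\,\langle a_r\eta,\widetilde\eta\rangle,\qquad\Ps_\pi(r):=\sqrt{\sinh r}\,\langle a_r\eta_\pi,\widetilde\eta_\pi\rangle .$$

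\begin{lemma}\label{LemCrude}
There are an integer $A$ and a function $m\in L^1(d\pi)$ such that, for $R\geqslant2$ and smooth $w$ supported in $[1/R,\log R]$,
$$\int w\Ps\,dr=\int\!\!\int w\Ps_\pi\,dr\,d\pi,\qquad\Big|\int w\Ps_\pi\,dr\Big|\leqslant m(\pi)R^A\|w\|_{C^A}.$$
\end{lemma}

\begin{proof}
For suitable fixed $\chi,\widetilde\chi\in C_c^\infty(S)$, put $W(\widetilde ha_rh)=\widetilde\chi(\widetilde h)\chi(h)w(r)/\sqrt{\sinh r}$. Then $\int w\Ps\,dr=\int_GW(g)\langle g\eta,\widetilde\eta\rangle\,dg$, and likewise for each $\pi$. Insert $\eta=\sum D_i\xi_i$ and $\widetilde\eta=\sum\widetilde D_l\widetilde\xi_l$, and move the differential operators onto $W$. By \eqref{Br}, the resulting functions have $L^1$-norm $O(R^A\|w\|_{C^A})$. The remaining matrix coefficients are those of $L^2$-vectors. Both claims follow, with $m(\pi)$ a constant multiple of $\sum_{i,l}\|\xi_{i,\pi}\|\|\widetilde\xi_{l,\pi}\|$.
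\end{proof}

From \eqref{Br} and $[\mathsf B_r,\mathsf B]=\sinh r\,\mathsf A$ we obtain
$$\Omega=-\mathsf A^2-\coth r\;\mathsf A+\frac{\mathsf B^2-2\cosh r\;\mathsf B\mathsf B_r+\mathsf B_r^2}{\sinh^2r}.$$
Both $\eta_\pi$ and $\widetilde\eta_\pi$ are eigenvectors of $\mathsf B$. So for \emph{every} $\pi$, including the discrete series, the complementary series and the trivial representation,
\begin{equation}\label{ODE}
\Ps_\pi''+\left(\lambda_\pi-\tfrac14+V\right)\Ps_\pi=0,\qquad V(r)=\frac{\kappa_1+\kappa_2\cosh r}{\sinh^2r},
\end{equation}
where $\kappa_1,\kappa_2$ depend only on the four weights.

For the principal series we need the leading term of $\Ps_\pi$. It is computed in Section \ref{SecLocal}. Put $\gamma_\pm=\sqrt{\pi/2}\,e^{\mp i\pi/4}$.

\begin{proposition}\label{PropLocal}
For $t=t_\pi\geqslant t_0$ and $r\geqslant1/t$,
$$\Ps_\pi(r)=t^{-1/2}\sum_\pm\gamma_\pm c_\pi^\pm\overline{\widetilde c_\pi^{\,\pm}}\,e^{\mp itr}+O\left(|c_\pi||\widetilde c_\pi|\,t^{-3/2}\left(1+r^{-1}\right)\right).$$
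\end{proposition}

\subsection{The non-resonant spectrum}

\begin{lemma}\label{LemNonres}
Let $T$ be large, $T^\eps\leqslant K\leqslant T$ and $1/T\leqslant\rho\leqslant1$. Let $I\subset[\rho/2,3\log T]$ be an interval. Let $a$ be smooth and supported in $I$, and let $\Phi$ be smooth and real on $I$, with
$$a^{(l)}\ll_l\rho^{-l}\quad(l\geqslant0),\qquad\Phi^{(l)}\ll_lK\rho^{-l}\quad(l\geqslant1).$$
Let $\Sigma$ be a set of $\pi$ such that $|\lambda_\pi-\frac14-\Phi'^2|\gg(K/\rho)^2$ on $\Sigma\times I$. Then for every $N$,
$$\int_\Sigma\Big|\int\Ps_\pi\,ae^{i\Phi}\,dr\Big|\,d\pi\ll_NT^{-N}.$$
\end{lemma}

\begin{proof}
Put $b=a/(\lambda_\pi-\frac14-\Phi'^2)$, so that $b^{(l)}\ll K^{-2}\rho^{2-l}$ uniformly in $\pi\in\Sigma$. Testing \eqref{ODE} against $be^{i\Phi}$ gives
$$\int\Ps_\pi\,ae^{i\Phi}dr=\int\Ps_\pi\,a_1e^{i\Phi}dr,\qquad a_1=-\left(2i\Phi'b'+i\Phi''b+b''+Vb\right).$$
As $V^{(l)}\ll\rho^{-2-l}$ on $I$, we have $a_1^{(l)}\ll K^{-1}\rho^{-l}$. After $n$ such steps the amplitude satisfies $a_n^{(l)}\ll K^{-n}\rho^{-l}$. Lemma \ref{LemCrude} with $R=T^3$ then bounds the inner integral by $O_n(m(\pi)T^{5A}K^{-n})$. It remains to take $n$ large.
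\end{proof}

\section{A Fourfold Period}
Fix a pair $(O_1,O_2)$, with vector $\eta$ and measure $\nu$. Its two \emph{dual pairs} are $(\Ob_1,O_1)$ and $(O_2,\Ob_2)$. We denote their vectors, coefficients and measures by $\eta_i$, $c^\pm_{i,\pi}$ and $\nu_i$, for $i=1,2$. Their exponents $\theta_i=2\re s_i$ satisfy $\theta_1+\theta_2=2\theta$. In this section,
$$\Ps(r)=\sqrt{\sinh r}\,\langle a_r\eta,\eta\rangle,\qquad\Ps^*(r)=\sqrt{\sinh r}\,\langle a_r\eta_1,\eta_2\rangle .$$

\subsection{The functional equation}
For $r>0$ define $r^*>0$ by \eqref{Dual}. Equivalently,
\begin{equation}\label{Star}
e^{r^*}=\coth^2(r/4),\qquad r=4\operatorname{artanh}(e^{-r^*/2}),\qquad\frac{dr}{dr^*}=-\sinh(r/2).
\end{equation}

\begin{proposition}\label{PropFE}
As distributions on $r>0$,
$$\Ps(r)=\sinh(r/2)^{\frac32-2\theta}\,\Ps^*(r^*).$$
\end{proposition}

\begin{proof}
Let $Q(x_1,x_2,x_3,x_4)$ be the distribution \eqref{Four} multiplied by $|x_1|^{s_1}|x_2|^{s_2}|x_3|^{\overline s_1}|x_4|^{\overline s_2}$, on quadruples of distinct non-zero real numbers. By \eqref{Equiv} and the invariance of the measure on $X$, it is locally a smooth function times a distribution in the cross ratio. It can therefore be restricted to any curve on which the cross ratio has non-zero derivative. Grouping the factors in the two ways and using \eqref{Eta}, we have
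$$\langle a_r\eta,\eta\rangle=Q(e^r,-e^r,1,-1),\qquad\langle a_{r^*}\eta_1,\eta_2\rangle=Q(-e^{r^*},-1,e^{r^*},1).$$
The first quadruple is mapped to the second by
$$g(x)=\coth(r/4)\,\frac{e^{r/2}+x}{e^{r/2}-x},$$
which belongs to $G$. At each of the four points,
$$\left|\frac{xg'(x)}{g(x)}\right|=\frac{2e^{r/2}|x|}{|e^r-x^2|}=\frac1{\sinh(r/2)}.$$
The weights add up to $2\theta$, so \eqref{Equiv} gives $\langle a_r\eta,\eta\rangle=\sinh(r/2)^{-2\theta}\langle a_{r^*}\eta_1,\eta_2\rangle$. Finally, $\sinh r/\sinh r^*=\sinh^3(r/2)$.
\end{proof}

We test this identity at frequency $T$ and scale $1/\Delta$. Let $T$ be large and
$$2\leqslant\Delta\leqslant T^{1-\eps},\qquad K=T/\Delta,\qquad\tau\in[T,3T].$$
Let $\psi$ be real, supported in $[\frac12,2]$, with $\psi^{(l)}\ll_l1$. We set
$$\mathscr I^\pm(\tau):=T^{\frac52-2\theta}\int\Ps(r)\psi(\Delta r)e^{\pm i\tau r}dr .$$

\subsection{Expansion at height $T$}
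Let $\nu_T^\pm$ be the restriction of $(t/T)^{2\theta-5/2}d\nu^\pm(t)$ to $[T/2,4T]$. It is a positive measure, comparable to $\nu^\pm$ on this interval.

\begin{lemma}\label{LemDirect}
We have
$$\mathscr I^\pm(\tau)=\gamma_\pm\int\!\!\int\psi(\Delta r)e^{\pm i(\tau-t)r}\,dr\,d\nu_T^\pm(t)+O(T).$$
\end{lemma}

\begin{proof}
Expand $\Ps$ by Lemma \ref{LemCrude}. Lemma \ref{LemNonres}, with $\rho=1/\Delta$ and $\Phi=\pm\tau r$, removes all $\pi$ except the principal series with $t_\pi\in[T/2,4T]$. To these we apply Proposition \ref{PropLocal}. The term with $e^{\mp itr}$ gives the stated integral. The other exponential, after one integration by parts, contributes $O(|c_\pi|^2T^{-3/2})$ to the $r$-integral. So does the error term. By Lemma \ref{LemMean}, the total error is $\ll T^{\frac52-2\theta}\,T^{2\theta}\,T^{-\frac32}=T$.
\end{proof}

\subsection{Expansion at height $T/\Delta$}

\begin{lemma}\label{LemDual}
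If $\alpha$ is admissible for both dual pairs, then
$$\int_T^{3T}|\mathscr I^\pm(\tau)|^2d\tau\ll\Delta K^\alpha .$$
\end{lemma}

\begin{proof}
Insert Proposition \ref{PropFE} and take $r^*$ as the variable. It runs over an interval $I\subset[1,3\log T]$ of bounded length. By \eqref{Star}, $r$ and all its derivatives in $r^*$ are $O(1/\Delta)$ on $I$. So the amplitude is a power of $\Delta$ times a function with bounded derivatives, and the phase $\Phi=\pm\tau r$ satisfies
$$\Phi^{(l)}\ll_lK,\qquad K/4\leqslant|\Phi'|=\tau\sinh(r/2)\leqslant\tfrac72K .$$
By Lemma \ref{LemNonres} with $\rho=1$, we may replace $\Ps^*$ by
$$\Ps^*_K:=\int_{K/8\leqslant t_\pi\leqslant4K}\Ps^*_\pi\,d\pi$$
with an error $O(T^{-N})$ in $\mathscr I^\pm(\tau)$. The function $\Ps_K^*$ does not depend on $\tau$. Returning to the variable $r$ and applying Plancherel's theorem, we get
\begin{equation}\label{Planch}
\begin{split}
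\int_T^{3T}|\mathscr I^\pm|^2d\tau&\ll1+T^{5-4\theta}\Delta^{4\theta-3}\int|\psi(\Delta r)\Ps_K^*(r^*)|^2dr\\
&\ll1+\Delta K^{5-4\theta}\int_I|\Ps^*_K(r^*)|^2dr^* .
\end{split}
\end{equation}

By Proposition \ref{PropLocal}, Lemma \ref{LemMean} and $\theta_1+\theta_2=2\theta$, we have on $I$
$$K^{\frac52-2\theta}\Ps_K^*(r^*)=\sum_\pm\int e^{\mp itr^*}d\omega^\pm(t)+O(K).$$
Here $\omega^\pm$ is the image under $\pi\mapsto t_\pi$ of $\gamma_\pm K^{\frac52-2\theta}t_\pi^{-1/2}c^\pm_{1,\pi}\overline{c^\pm_{2,\pi}}\,d\pi$, restricted to $[K/8,4K]$. By Cauchy--Schwarz,
$$|\omega^\pm|([n,n+1))^2\ll\nu_1[n]\,\nu_2[n].$$
Majorize $\mathbf 1_I$ by a translate of a fixed function in $C_c^\infty(\R)$ and open the square. This gives
$$\int_I\Big|\int e^{\mp itr^*}d\omega^\pm(t)\Big|^2dr^*\ll\int\!\!\int\frac{d|\omega^\pm|(t)\,d|\omega^\pm|(t')}{1+(t-t')^2}\ll\sum_{n\leqslant4K}\nu_1[n]\,\nu_2[n]\ll K^\alpha .$$
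The term $O(K)$ contributes $O(K^2)$. The lemma now follows from \eqref{Planch}.
\end{proof}

\subsection{Short intervals}

\begin{proposition}\label{PropShort}
Suppose that $\alpha$ is admissible for both dual pairs, and let $\eps>0$. There is a constant $C$ such that, for large $T$ and $2\leqslant H\leqslant T^{1-\eps}$,
\begin{equation}\label{Short}
\int_T^{3T}\Big(\nu([\tau-H,\tau+H])-CHT^{1+\eps}\Big)_+^2d\tau\ll H^3\Big(\frac TH\Big)^\alpha .
\end{equation}
If $T$ and $H$ are moreover integers, then
\begin{equation}\label{Large}
\sum_{\substack{T\leqslant n<2T\\ \nu[n]>2CHT^{1+\eps}}}\nu[n]^2\ll H^2\Big(\frac TH\Big)^\alpha .
\end{equation}
\end{proposition}

\begin{proof}
Fix a real even $\varphi\in C_c^\infty(-1,1)$ such that $\widehat\varphi(x)=\int\varphi(r)e^{ixr}dr$ is non-negative everywhere and at least $1$ on $[-1,1]$. By positivity,
\begin{equation}\label{Pos}
\frac{\nu^\pm([\tau-H,\tau+H])}H\ll\int\!\!\int\varphi(Hr)e^{\pm i(\tau-t)r}\,dr\,d\nu^\pm_T(t).
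\end{equation}
Fix a real even smooth $\chi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $\Delta$ run over the numbers $2^lH\leqslant T^{1-\eps}$ with $l\geqslant0$, and let $\Delta_1$ be the next term of this sequence. Then
$$\varphi(Hr)=\varphi(Hr)\chi(\Delta_1r)+\sum_\Delta\psi_\Delta(\Delta|r|),$$
where $\psi_\Delta(u)=\varphi(Hu/\Delta)(\chi(u)-\chi(2u))$ for $u>0$. The functions $\psi_\Delta$ satisfy our conditions on $\psi$, uniformly in $H$ and $\Delta$.

By Lemma \ref{LemMean}, the first term contributes $O(T^2/\Delta_1)=O(T^{1+\eps})$ to the right side of \eqref{Pos}. In each other term, the ranges $r>0$ and $r<0$ give complex conjugate quantities, which Lemma \ref{LemDirect} evaluates. Hence
$$\frac{\nu([\tau-H,\tau+H])}H\ll T^{1+\eps}+\sum_\pm\sum_\Delta|\mathscr I^\pm_\Delta(\tau)| .$$
By Lemma \ref{LemDual}, the norm of the double sum in $L^2([T,3T])$ is
$$\ll\sum_\Delta\Delta^{1/2}(T/\Delta)^{\alpha/2}\ll H^{1/2}(T/H)^{\alpha/2}.$$
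This proves \eqref{Short}.

For \eqref{Large}, cover $[T,2T)$ by disjoint intervals $J=[T+lH,T+(l+1)H)\subset[T,3T]$. Suppose that $J$ contains an $n$ from the sum. Then $\nu(J)>2CHT^{1+\eps}$, so the integrand of \eqref{Short} is at least $\frac14\nu(J)^2$ on $J$. Since $\sum_{n\in J}\nu[n]^2\leqslant\nu(J)^2$, the claim follows from \eqref{Short}.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{PropMain}
For every pair of automorphic distributions, \eqref{Short} holds with $\alpha=3+\eps$, and
\begin{equation}\label{Main}
\sum_{n\leqslant T}\nu[n]^p\ll T^{p+1+\eps}\qquad(p=2,3).
\end{equation}
\end{proposition}

\begin{proof}
First fix one distribution $O$ and consider the two pairs $(O,\Ob)$ and $(\Ob,O)$. Their dual pairs are again among these two. Suppose that $\alpha\in(3,4]$ is admissible for both; by Lemma \ref{LemMean} this is true for $\alpha=4$. Let $\nu$ be the measure of either pair. Lemma \ref{LemMean} bounds the small values of $\nu[n]$ and \eqref{Large} bounds the large ones:
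$$\sum_{T\leqslant n<2T}\nu[n]^2\ll HT^{3+\eps}+H^{2-\alpha}T^\alpha .$$
We choose $H=\lceil T^{(\alpha-3)/(\alpha-1)}\rceil$, which lies in the allowed range for large $T$ and small $\eps$. It follows that
$$3+\frac{\alpha-3}{\alpha-1}+\eps\leqslant3+\frac{\alpha-3}2+\eps$$
is admissible for both pairs, for every $\eps>0$. Finitely many repetitions show that every $\alpha>3$ is admissible for them.

Now let $(O_1,O_2)$ be arbitrary. Its dual pairs are of the type just treated, so Proposition \ref{PropShort} applies with $\alpha=3+\eps$. Enlarge $C$ so that $\nu[n]\leqslant CT^2$ for all $n<2T$. For $4CT^{1+\eps}\leqslant U\leqslant CT^2$, take $H=\lfloor U/(2CT^{1+\eps})\rfloor$ in \eqref{Large}. This gives
$$\sum_{\substack{T\leqslant n<2T\\ \nu[n]>U}}\nu[n]^2\ll\frac{T^{3+\eps}}H\ll\frac{T^{4+2\eps}}U .$$
So the terms with $U<\nu[n]\leqslant2U$ contribute $O(U^{p-3}T^{4+2\eps})=O(T^{p+1+2\eps})$ to the $p$-th moment, and $O(\log T)$ values of $U$ suffice. By Lemma \ref{LemMean}, the terms with $\nu[n]\leqslant4CT^{1+\eps}$ contribute $O(T^{p+1+2\eps})$. Summing over dyadic $T$ and renaming $\eps$ proves \eqref{Main}.
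\end{proof}

\subsection{Comparison with the classical periods}
Under Hypothesis \ref{Hyp1} we take $(O_1,O_2)=(O_{f_1},\Ob_{f_2})$.

\begin{lemma}\label{LemCompare}
For $t=t_\pi\geqslant t_0$ we have $t^{2-2k}e^{\pi t}\|F_\pi\|^2\ll t^{2-2\theta}|c_\pi|^2$.
\end{lemma}

\begin{proof}
Put $\sigma=\frac12+it$. The vector $F$ is spherical, so $F_\pi=C_\pi v_\sigma^\circ$ with $|C_\pi|\asymp\|F_\pi\|$.

\emph{Case} (M). Here $0<\theta\leqslant1$ and $|\re\delta|<\frac12$. Hence \eqref{Kernel} is locally integrable on $(\Pb)^3$ and defines an invariant trilinear form. We claim that this form is $\langle B_\pi(\cdot),\cdot\rangle$.

By Lemma \ref{LemKernel}, the difference is supported on $x_1=x_2$. It therefore factors through the jets of some finite order along this diagonal. The space of such jets has a finite filtration with quotients $\D_{2-s_1-s_2+n}$, $n\geqslant0$. Since $t>|s_1+s_2|$, none of these has Casimir eigenvalue $\sigma(1-\sigma)$. So the difference is zero.

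As $F=B(v^\circ_{1-s_1}\otimes v^\circ_{1-s_2})$, the number $\langle F_\pi,v_\sigma^\circ\rangle$ is the integral of \eqref{Kernel} against three spherical vectors. The reflection $x\mapsto-x$ exchanges the two orbits. After the substitution $x=\tan(\phi/2)$ we thus find $|C_\pi|\ll|c_\pi^++c_\pi^-|\,|\mathscr J|$, where
$$\mathscr J=\frac1{(2\pi)^3}\int_{[0,2\pi]^3}\big|\sin\tfrac{\phi_1-\phi_2}2\big|^{2a}\big|\sin\tfrac{\phi_1-\phi_3}2\big|^{2b}\big|\sin\tfrac{\phi_2-\phi_3}2\big|^{2c}\,d\phi$$
and $2a=\sigma-s_1-s_2$, $2b=-\sigma-\delta$, $2c=-\sigma+\delta$. The integral formula of Bernstein and Reznikov \cite[Appendix]{BR2} states that
$$\mathscr J=\frac{\Gamma(a+\frac12)\Gamma(b+\frac12)\Gamma(c+\frac12)\Gamma(a+b+c+1)}{\pi^{3/2}\,\Gamma(a+b+1)\Gamma(a+c+1)\Gamma(b+c+1)} .$$
Here $a+b=-s_1$, $a+c=-s_2$ and $b+c=-\sigma$. Stirling's formula gives $\mathscr J\ll t^{-\theta}e^{-\pi t/2}$, as required.

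\emph{Case} (H). Here $\theta=k$ and $\delta=0$. The map $B$ is the boundary value of
$$\Psi(z,w)=O_{f_1}(z)\overline{O_{f_2}(w)}\in L^2(X),$$
which is holomorphic in $(z,\overline w)$ and satisfies $\Psi(i,i)=F$. By equivariance, $\Psi(z,z)_\pi(x)=C_\pi y^{-k}(y/|x-z|^2)^\sigma$, where $y=\operatorname{Im}z$. A holomorphic function of $(z,\overline w)$ is determined by its values on $z=w$, so
$$\Psi(z,w)_\pi(x)=C_\pi\Big(\frac{z-\overline w}{2i}\Big)^{-k}\Big(\frac1{2i(x-z)}-\frac1{2i(x-\overline w)}\Big)^\sigma .$$
The last bracket has positive real part, and the principal branch is meant. If $|x|>1$ and $(z,w)\to(1,-1)$, the bracket tends to $-i/(x^2-1)$. Comparing with \eqref{Kernel}, we get $|c_\pi^-|=e^{\pi t/2}|C_\pi|$, which proves the claim.
\end{proof}

\subsection{Proof of Theorems \ref{Thm1} and \ref{Thm2}}
By \eqref{Mspec} and Lemma \ref{LemCompare}, we have $\M(I)\ll\nu(I)$ for $I\subset[t_0,\infty)$. Also $\M$ is finite on bounded intervals, so we may assume that $T$ is large. Theorem \ref{Thm2} now follows from \eqref{Main}.

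For $2\leqslant H\leqslant T^{1-\eps}$, Theorem \ref{Thm1} follows from \eqref{Short} with $\alpha=3+\eps$. The range $1\leqslant H<2$ reduces to $H=2$ after doubling $C$. For $H>T^{1-\eps}$ the integrand vanishes by Lemma \ref{LemMean}, if $C$ is large enough. \qed

\section{Proof of Theorem \ref{Thm3} and Corollary \ref{Cor4}}
Let $\Gamma=\PSL_2(\Z)$, and let $\nu$ be the measure of $(O_{f_1},\Ob_{f_2})$. We decompose $L^2(X)$ compatibly with the Hecke operators.

\begin{proof}[Proof of Theorem \ref{Thm3}]
Let $\pi$ be generated by $u_j$, with $t_j\geqslant t_0$. We claim that
\begin{equation}\label{LvsC}
0\leqslant L(f_1\otimes f_2\otimes u_j,\tfrac12)\ll L(\Ad u_j,1)\,t_j^{2-2\theta}|c_\pi|^2 .
\end{equation}
In case (H), Watson's formula \cite{Watson} reads
$$|\langle F,u_j\rangle|^2=C(f_1,f_2)\,\big|\Gamma(k-\tfrac12+it_j)\big|^2\,\frac{L(f_1\otimes f_2\otimes u_j,\frac12)}{L(\Ad u_j,1)}$$
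with $C(f_1,f_2)>0$. Then \eqref{LvsC} follows from Stirling's formula and Lemma \ref{LemCompare}.

In case (M) the spherical period may vanish for reasons of parity, so we use Ichino's formula \cite{Ichino}. Let $\varphi_1,\varphi_2,\varphi_3$ be $\mathrm{SO}(2)$-finite vectors in the representations generated by $f_1,f_2,u_j$, viewed on $X=\PGL_2(\Z)\backslash\PGL_2(\R)$. The formula states that
$$\Big|\int_X\varphi_1\varphi_2\varphi_3\Big|^2=C(f_1,f_2)\,\frac{L(f_1\otimes f_2\otimes u_j,\frac12)}{L(\Ad u_j,1)}\int_{\PGL_2(\R)}\prod_{i=1}^3\langle g\varphi_i,\varphi_i\rangle\,dg$$
with $C(f_1,f_2)>0$. In level one, the three representations are unitary principal series, possibly twisted by the sign character. In particular $\theta=1$.

The group $\PGL_2(\R)$ acts simply transitively on triples of distinct points of $\Pb$. This identifies the tensor product of the three representations with the regular representation. The vector $\varphi_1\otimes\varphi_2\otimes\varphi_3$ corresponds to a function $\Xi\in L^1\cap L^2(\PGL_2(\R))$, and the last integral equals $|\int\Xi|^2$. Moreover $\int\Xi$ is the trilinear form with kernel \eqref{Kernel}, for two coefficients whose common modulus is an absolute constant. Two linear forms with proportional absolute values are proportional. Hence $|c_\pi^\pm|^2$ is a fixed positive multiple of $L(f_1\otimes f_2\otimes u_j,\frac12)/L(\Ad u_j,1)$, and \eqref{LvsC} holds.

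Finally, $L(\Ad u_j,1)\ll t_j^\eps$ by \cite{Iwaniec}. So the central values with $t_j\in[n,n+1)$ add up to $O(n^\eps\nu[n])$ for $n\geqslant t_0$, and the theorem follows from \eqref{Main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor4}]
Write $L(s)=L(f_1\otimes f_2,s)$. Rankin--Selberg unfolding and Stirling's formula give, for $t\geqslant1$,
$$t^{2-2k}e^{\pi t}\left|\left\langle F,E(\cdot,\tfrac12+it)\right\rangle\right|^2\asymp\frac{|L(\frac12+it)|^2}{|\zeta(1+2it)|^2}.$$
Put $b_n=\int_n^{n+1}|L(\frac12+it)|^2dt$. Since $\zeta(1+2it)\ll\log(2+t)$ and $|L(\frac12+it)|$ is even in $t$, Theorem \ref{Thm2} gives
\begin{equation}\label{bn}
\sum_{|n|\leqslant T}b_n^3\ll T^{4+\eps}.
\end{equation}

We pass to pointwise values as in \cite{HB}. Let $\kappa=1/\log T$, and apply Cauchy's formula to $L(s+w)^2e^{w^2}/w$ twice. First use the lines $\re w=\pm\kappa$ and the functional equation. For $|t|\leqslant T$ this gives
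$$|L(\tfrac12+it)|^2\ll\log T\int_\R|L(\tfrac12+\kappa+it+iv)|^2e^{-v^2/2}dv .$$
Then use the lines $\re w=2$ and $\re w=-\kappa$. A possible pole of $L$ at $1$ contributes $O(1)$, so for all real $u$
$$|L(\tfrac12+\kappa+iu)|^2\ll1+\log T\int_\R|L(\tfrac12+iu+iv)|^2e^{-v^2}dv .$$
Together these yield $|L(\frac12+it)|^2\ll(\log T)^2\big(1+\sum_ne^{-|n-t|}b_n\big)$. We take cubes, integrate over $[0,T]$, and conclude by H\"older's inequality and \eqref{bn}.
\end{proof}

\section{An Archimedean Computation}\label{SecLocal}
It remains to prove Proposition \ref{PropLocal}. We use stationary phase for $r\in[1,2]$ and then extend the result by the differential equation. We drop the index $\pi$ from the coefficients, and write $\delta,\widetilde\delta$ for the differences of weights of the two pairs.

Let $r\in[1,2]$, $q=e^{-r}$ and $\sigma=\frac12+it$. By Lemma \ref{LemKernel}, the distributions $a_r\eta_\pi$ and $\widetilde\eta_\pi$ are singular only at $\pm1/q$ and at $\pm1$, respectively. These sets are disjoint, so the matrix coefficient is the pairing of the two distributions:
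\begin{equation}\label{Osc}
\langle a_r\eta_\pi,\widetilde\eta_\pi\rangle=q^\sigma\int_\R\eta_\pi(qx)\overline{\widetilde\eta_\pi(x)}\,dx
=q^{1/2}\int_\R\frac{c(x)\,b(x)\,e^{it\Theta(x)}}{|(1-x^2)(1-q^2x^2)|^{1/2}}\,dx .
\end{equation}
Here
$$\Theta(x)=\log\left|\frac{1-x^2}{1-q^2x^2}\right|-r,\qquad b(x)=\left|\frac{1+qx}{1-qx}\right|^{\delta}\left|\frac{1+x}{1-x}\right|^{\overline{\widetilde\delta}},$$
and
$$c(x)=\begin{cases}c^+\overline{\widetilde c^{\,+}}&\text{if }|x|<1,\\ c^+\overline{\widetilde c^{\,-}}&\text{if }1<|x|<1/q,\\ c^-\overline{\widetilde c^{\,-}}&\text{if }|x|>1/q.\end{cases}$$

Take a smooth partition of unity on $\Pb$, independent of $t$. On either side of each of the four singular points, one of the functions $y=e^{\pm\Theta}$ is a smooth coordinate that vanishes at the point. The corresponding part of \eqref{Osc} is a value of $c(x)$ times
$$\int_0^\infty y^{z\pm it}\phi(y)\,dy,$$
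defined by analytic continuation in $z$. Here $z$ is fixed, and $\phi\in C_c^\infty([0,\infty))$ does not depend on $t$. Repeated integration by parts shows that this integral is $O(t^{-N})$.

Away from the singular points,
$$\Theta'(x)=-\frac{2(1-q^2)x}{(1-x^2)(1-q^2x^2)},$$
so the critical points on $\Pb$ are $0$ and $\infty$. Near $0$ we have $\Theta(x)=-r-(1-q^2)x^2+O(x^4)$ and $b(0)=1$. By stationary phase, this point contributes
$$c^+\overline{\widetilde c^{\,+}}\,\Big(\frac{\pi q}{t(1-q^2)}\Big)^{1/2}e^{-itr-i\pi/4}\left(1+O(t^{-1})\right).$$
The substitution $x\mapsto1/(qx)$ preserves the measure $|(1-x^2)(1-q^2x^2)|^{-1/2}|dx|$ and changes $\Theta$ into $-\Theta$. Since $b(\infty)=1$, the point $\infty$ contributes the same expression with $c^-\overline{\widetilde c^{\,-}}$ and the conjugate exponential. As $q/(1-q^2)=1/(2\sinh r)$, we obtain
\begin{equation}\label{Compact}
t^{1/2}\Ps_\pi(r)=\sum_\pm\gamma_\pm c^\pm\overline{\widetilde c^{\,\pm}}\,e^{\mp itr}+O\left(|c||\widetilde c|/t\right),\qquad1\leqslant r\leqslant2 .
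\end{equation}

Now consider \eqref{ODE} with $\lambda_\pi-\frac14=t^2$. It has two solutions $J_\pm$ defined by the Volterra equations
$$J_\pm(r)=e^{\mp itr}-\int_r^\infty\frac{\sin t(u-r)}t\,V(u)J_\pm(u)\,du .$$
Since $\int_r^\infty|V|\ll1/r$, iteration gives
$$J_\pm(r)=e^{\mp itr}+O\left(1/(tr)\right),\qquad r\geqslant1/t .$$
Write $t^{1/2}\Ps_\pi=A_+J_++A_-J_-$. The Gram matrix of $e^{itr}$ and $e^{-itr}$ in $L^2([1,2])$ is the identity up to $O(1/t)$. For $t\geqslant t_0$, comparison with \eqref{Compact} therefore gives
$$A_\pm=\gamma_\pm c^\pm\overline{\widetilde c^{\,\pm}}+O\left(|c||\widetilde c|/t\right).$$
Inserting this together with the estimate for $J_\pm$ proves Proposition \ref{PropLocal}. \qed

\end{document}
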